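\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem*{que}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{On Alternating Sumsets in the Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
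We prove that for every integer $k$ and every function $F$ there is an infinite sequence $a_1<b_1<a_2<b_2<\cdots$, each term exceeding $F$ of its predecessor, such that $a_i+b_j$ is prime whenever $i\le\max\{j,k\}$. The case $k=1$ is a theorem of Tao and Ziegler \cite{TZ}. The case $k=\infty$ is the conjecture that the primes contain the sum of two infinite sets, which we do not prove. The proof combines a Maynard sieve localised to Bohr sets, a transference argument, and a replication construction which forces two independent samples of the sieve to extend one another.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Our subject is how much of an infinite sumset can be found inside the primes. We approach it through the following question.

\begin{que}
Positive integers $a_1,b_1,a_2,b_2,\dots$ are to be chosen in this order, and each must exceed a bound depending in an arbitrary way on the earlier ones. For how long can all the sums $a_i+b_j$ be kept prime?
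\end{que}

One expects to be able to continue for ever, which is equivalent to the following conjecture.

\begin{conj}[{\cite[Conjecture 4.1]{KMRR}, \cite[Problem 3]{Ruz}}]\label{conj:main}
There are infinite sets $A,B\subseteq\N$ such that $a+b$ is prime for all $a\in A$ and $b\in B$.
\end{conj}

Granville \cite{Gra} deduced Conjecture \ref{conj:main} from the prime tuples conjecture. The analogue for sets of positive density, conjectured by Erd\H{o}s, is a theorem of Moreira, Richter and Robertson \cite{MRR}. Unconditionally, the work of Maynard \cite{May} allows $B$ to be infinite and $A$ to have any finite size. Tao and Ziegler \cite[Corollary 1.6]{TZ} went further, and found infinite increasing sequences with $a_i+b_j$ prime whenever $i<j$. Li and Su \cite{LS} deduced a version with summands in the shifted primes.

These unconditional results are one-sided. Each new $b_j$ is compatible with the earlier $a_i$, but a new $a_i$ need not be compatible with any earlier $b_j$. We show that both requirements can be met for any finite number of rounds.

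\begin{thm}\label{thm:main}
Let $k\in\N$ and let $F:\N\to\N$ be any function. There are positive integers $a_1<b_1<a_2<b_2<\cdots$ satisfying
\begin{equation}\label{eq:growth}
b_i>F(a_i),\qquad a_{i+1}>F(b_i)
\end{equation}
for all $i$, such that $a_i+b_j$ is prime whenever $i\le\max\{j,k\}$.
\end{thm}

After passing to subsequences, the theorem of Tao and Ziegler is the case $k=1$, and Conjecture \ref{conj:main} is the case $k=\infty$. Thus we obtain every finite case, but we fall short of the conjecture itself, for a reason explained in Section \ref{sec:limit}. Condition \eqref{eq:growth} carries the content of the theorem. Without constraints on the sizes one could simply relabel the sequences of \cite{TZ}, whereas results on linear equations in primes, such as \cite{Bal}, do not allow the variables to lie at arbitrarily distant scales.

As a corollary, there can be infinitely many choices at every step. We write $\exists^\infty$ for `there are infinitely many positive integers'.

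\begin{cor}\label{cor:quant}
For every $k\in\N$,
\[
\exists^\infty a_1\ \exists^\infty b_1\cdots\exists^\infty a_k\ \exists^\infty b_k\quad\text{such that $a_i+b_j$ is prime for all $i,j\le k$.}
\]
\end{cor}
\begin{proof}
Call a tuple $(a_1,b_1,\dots,a_k,b_k)$ good if all $a_i+b_j$ are prime. By downward induction, call a shorter tuple good if it has infinitely many good extensions by one term, and call all other tuples bad. Suppose the empty tuple is bad. Let $F(x)$ exceed the last term of every good one-term extension of every bad tuple with entries at most $x$; there are only finitely many such extensions. Apply Theorem \ref{thm:main} with $k+1$ in place of $k$. By induction every initial segment of $(a_2,b_2,\dots,a_{k+1},b_{k+1})$ is bad, yet the whole tuple is good.
\end{proof}

The case $k=2$ of Corollary \ref{cor:quant} already contains the existence of bounded gaps between primes.

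\section{Outline}
We describe the ideas behind Theorem \ref{thm:main}, ignoring congruence conditions. Take finitely many disjoint finite sets of integers, called blocks, with union $H$. Choose a random integer $\mathbf n$ according to a product of sieve weights, one for each block, where the block $D$ receives a share of order $1/\log|D|$ of the sieve level. If these shares have bounded sum, then first and second moments show that
\[
\bS=\{h\in H:\mathbf n+h\text{ is prime}\}
\]
meets each block with probability at least an absolute constant $c$.

We build the blocks in stages, and look for the $a_i$ in one sample $\bS$ and for the $b_j$ in an independent sample $\bS'$. The natural attempt is to add, for each possible outcome $S$ of the earlier stages, a block of very large integers $d$ for which $d+S$ consists of primes. Then, with probability at least $c$, the sample $\bS$ contains a new element compatible with the earlier part of $\bS'$. We say that $\bS$ serves $\bS'$. Since $c<1/2$, this does not force the samples to serve each other: the relation could be a tournament, and the same one at every stage.

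To break the tournament, we replace the earlier structure by $J$ translated copies. We then add a block for each $J$-tuple of outcomes $(S_1,\dots,S_J)$, whose elements serve $S_j$ when measured from the $j$-th copy. A subset of a product space with measure at least $c/2$ has almost full projection to most coordinates. So with probability at least $c/2$, the sample $\bS$, seen from a typical copy, serves almost every outcome. This is a property of $\bS$ alone, and so by independence both samples have it with probability at least $c^2/4$. They then almost always serve each other. Taking many stages gives the required alternation.

The new blocks require translations $u_1,\dots,u_J$ such that, for every tuple, all the sets $d-u_j+S_j$ consist of primes for many $d$. This could fail if different outcomes occurred only in disjoint Bohr sets. We therefore localise $\mathbf n$ to a Bohr set on which all the outcomes under consideration are uniformly distributed. A Bombieri--Vinogradov theorem for exponential sums shows that the moment estimates survive the localisation.

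\section{Acknowledgements}
Several ingredients come from earlier work. The block sieve with summable levels and the passage to a limiting measure are due to Tao and Ziegler \cite[Section 3]{TZ}, who build on \cite{May}, \cite{Pol} and the second moment argument of Banks, Freiberg and Maynard \cite{BFM}. Smoothing by Bohr sets follows Green \cite{Gre} and Green and Tao \cite{GT}, and the large values argument goes back to Bourgain \cite{Bou}. Maynard's sieve was combined with Bohr sets and transference by Matom\"aki and Shao \cite{MS}. The replication step resembles Zykov's construction \cite{Zyk} of triangle-free graphs with large chromatic number.

\section{Notation}
The letter $p$ denotes a prime, $[N]=\{1,\dots,N\}$, $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to the nearest integer. Asymptotic notation refers to $N\to\infty$, and we put
\[
w:=\log\log\log N,\qquad W:=\prod_{p\le w}p.
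\]
For a finitely supported function $f$ on $\Z$, let
\[
\widehat f(\alpha):=\frac1N\sum_xf(x)e(\alpha x),\qquad \|f\|_u:=\sup_\alpha|\widehat f(\alpha)|,
\]
and, when $f$ is real,
\[
\rho_f(m):=\frac1N\sum_xf(x)f(x+m),\qquad \cM_t(f):=\frac1N\sum_m|\rho_f(m)|^t.
\]
Parseval's identity gives $\cM_2(f)=N\int_0^1|\widehat f|^4$.

For finite $S\subseteq\Z$, let $T(S)$ be the set of integers $n$ such that $n+s$ is prime for all $s\in S$. We call $S$ \emph{prime-producing} if $T(S)$ is infinite. A \emph{residue sequence} $\beta=(\beta_p)$ is a choice of a class modulo each prime. It determines a class modulo each squarefree integer, and it \emph{avoids} $H$ if $p\nmid\beta_p+h$ for all $p$ and all $h\in H$. A \emph{block system} $\cD$ is a finite collection of disjoint finite subsets of $\Z$, each with at least three elements. Its \emph{cost} is $\sum_{D\in\cD}1/\log|D|$. The \emph{support} of a random finite set is the family of values it takes with positive probability.

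\section{Reducing Theorem \ref{thm:main} to Proposition \ref{prop:sieve}}
Fix $k$ and $F$. We may assume that $F$ is nondecreasing and $F(x)\ge x$. Call a set of integers \emph{successful} if it contains a translate of $\{a_1,\dots,a_k\}$, for some positive integers $a_1<b_1<\dots<a_k<b_k$ which satisfy \eqref{eq:growth} and have all sums $a_i+b_j$ prime. A compactness argument reduces the theorem to the following statement.

\begin{prop}\label{prop:many}
There are a constant $c_1>0$ and finite sets $Y_m\subseteq\Z\cap[m,\infty)$, $m\in\N$, such that for every $M$ there is a random prime-producing set $\bS_M$ with
\[
\PP(\bS_M\cap Y_m\text{ is successful})\ge c_1\qquad(1\le m\le M).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} using Proposition \ref{prop:many}]
Let $\bS$ be a subsequential limit in law of the $\bS_M$ in the compact space $\{0,1\}^{\Z}$. A finite set which is not prime-producing lies in $\bS$ with probability zero. Hence almost surely every finite subset of $\bS$ is prime-producing. Each $\bS\cap Y_m$ is successful with probability at least $c_1$, so with probability at least $c_1$ infinitely many of them are.

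Fix an outcome with both properties. It is unbounded above, and some translate $A$ of it contains $a_1,\dots,a_k$, with $b_1,\dots,b_k$ as in the definition of a successful set. For $j>k$, choose in turn $a_j\in A$ with $a_j>F(b_{j-1})$, and $b_j\in T(\{a_1,\dots,a_j\})$ with $b_j>F(a_j)$.
\end{proof}

Next we make precise the idea that several patterns of primes occur densely in the same region. Fix a nonprincipal ultrafilter $\mathcal U$ on $\N$. Its only purpose is to make different choices of subsequences of $N$ compatible.

\begin{defn}\label{def:coherent}
Let $Q$ be squarefree and let $b$ be a class modulo $Q$. A finite family $\cF$ of finite sets of integers is \emph{$(Q,b)$-coherent} if there are $\delta>0$ and $\mathcal N\in\mathcal U$ with the following property. For each $N\in\mathcal N$ there are an integer $b_N\equiv b\pmod Q$, a set $E\subseteq[N]$, and functions $f_S,g_S:\Z\to[0,\infty)$ for $S\in\cF$, such that, as $N\to\infty$ in $\mathcal N$,
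\begin{enumerate}
\item[(i)] $b_N\to\infty$, $f_S\le N^{o(1)}$, and $f_S$ is supported on $\{x\in[N]:Wx+b_N\in T(S)\}$;
\item[(ii)] $|E|\ge\delta N$ and $\delta\one_E\le g_S\le2\cdot\one_{[-N,2N]}$;
\item[(iii)] $\cM_2(f_S-g_S)=o(1)$, and $\cM_t(f_S)=O_t(1)$ for every $t\in\N$.
\end{enumerate}
\end{defn}

Replacing $b_N$ by $b_N+v$ shows that, for $Q'\mid Q$, $v\in\Z$ and any finite set $H'$,
\begin{equation}\label{eq:hered}
\cF\text{ is $(Q,b)$-coherent}\ \Longrightarrow\ \{(S-v)\cap H':S\in\cF\}\text{ is $(Q',b+v)$-coherent.}
\end{equation}
Coherence will be used through the following lemma.

\begin{lem}\label{lem:translates}
Let $\cF_1,\dots,\cF_M$ be $(Q,b)$-coherent, and let $J,L\in\N$. There are multiples $u_1,\dots,u_J$ of $Q$, any two differing by more than $L$, with the following property. For every $i\le M$ and all $S_1,\dots,S_J\in\cF_i$, there are at least $L$ integers $d\equiv b\pmod Q$ such that
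\[
d-u_j\in T(S_j)\quad\text{and}\quad d-u_j>L\qquad(1\le j\le J).
\]
In particular, every member of a coherent family is prime-producing.
\end{lem}

\begin{proof}
We may use the same $\delta$ for all the families, and let $N$ tend to infinity in the intersection of their sets $\mathcal N$. Write $E_i$ for the set $E$ belonging to $\cF_i$. For $\mathbf y\in\Z^J$, put
\[
\Sigma_{\mathbf y}(f_1,\dots,f_J):=\frac1N\sum_{x\in[2N]}\prod_{j=1}^Jf_j(x-y_j).
\]
Choose $\mathbf y$ uniformly from $[N]^J$. Extending the sum over $\mathbf y$ to $\Z^J$, we have
\[
\E\,\Sigma_{\mathbf y}(f_1,\dots,f_J)^2\le\frac1{N^2}\sum_{x,x'\in[2N]}\prod_j\rho_{f_j}(x-x')\le\frac2N\sum_m\prod_j|\rho_{f_j}(m)|.
\]
By H\"older's inequality, (ii) and (iii), this is $o(1)$ if one of the functions has the form $f_S-g_S$ and each of the others has the form $f_S$ or $g_S$. By telescoping, with probability $1-o(1)$ we have
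\begin{equation}\label{eq:transfer}
\Sigma_{\mathbf y}(f_{S_1},\dots,f_{S_J})=\Sigma_{\mathbf y}(g_{S_1},\dots,g_{S_J})+o(1)\ge\delta^J\Sigma_{\mathbf y}(\one_{E_i},\dots,\one_{E_i})+o(1)
\end{equation}
for every $i$ and all $S_1,\dots,S_J\in\cF_i$. Jensen's inequality gives
\[
\E\prod_{i=1}^M\Sigma_{\mathbf y}(\one_{E_i},\dots,\one_{E_i})
=\frac1{N^M}\sum_{\mathbf x\in[2N]^M}\Bigg(\frac1N\sum_{y\in[N]}\prod_{i=1}^M\one_{E_i}(x_i-y)\Bigg)^J\ge\Big(\frac\delta2\Big)^{MJ}=:2\eta.
\]
Each factor on the left lies in $[0,1]$, so with probability at least $\eta$ all of them are at least $\eta$. For large $N$ we can therefore find $\mathbf y$ with distinct coordinates for which the left side of \eqref{eq:transfer} is always at least $\delta^J\eta/2$. By (i), each of these sums has $N^{1-o(1)}$ nonzero terms $x$. Take $u_j:=Wy_j$ and $d:=Wx+b_N$, where $b_N$ belongs to the family in question. For large $N$ we have $Q\mid W$ and $W,b_N>L$, so these choices are as required.
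\end{proof}

We now carry out the replication construction.

\begin{lem}\label{lem:construction}
Let $0<c<1$ and $\e>0$. There are a block system $\cD$ of cost at most $\e$ with union $H$, a residue sequence $\beta$ avoiding $H$, and a squarefree integer $Q$ with the following property. Suppose that $\bS$ is a random subset of $H$ which meets each block with probability at least $c$, and whose support is $(Q,\beta)$-coherent. Then $\bS$ is successful with probability at least $c^2/16$.
\end{lem}

\begin{proof}
Put $J:=\lceil16c^{-2}\log(2/c)\rceil$ and $R:=\lceil32k/c^2\rceil$.

\medskip\noindent\emph{Step 1: the blocks.} For $0\le r\le R$ we construct a block system $\cD_r$ with union $H_r$, a finite set $O_r\subseteq\Z$ of origins, an integer $z_r>|H_r|+|O_r|^2$, and classes $\beta_p$ for $p\le z_r$, such that
\begin{equation}\label{eq:local}
p\nmid\beta_p+h,\qquad p\nmid2\beta_p+o+o'-1\qquad(h\in H_r,\ o,o'\in O_r)
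\end{equation}
for all $p\le z_r$. Begin with $\cD_0=\varnothing$, $O_0=\{0\}$, $z_0=2$ and $\beta_2=1$.

Given stage $r$, put $n_r:=2^{J|H_r|}|O_r|^2$, and choose an integer $m_r\ge3$ with
\begin{equation}\label{eq:size}
\frac{n_r}{\log m_r}\le\frac{\e}{RJ^R}.
\end{equation}
Let $z_{r+1}:=z_r+J|H_r|+n_rm_r+J^2|O_r|^2$ and $Q_{r+1}:=\prod_{p\le z_{r+1}}p$. For $z_r<p\le z_{r+1}$ choose $\beta_p$ satisfying \eqref{eq:local}, which excludes fewer than $p$ classes. Let $\Delta_r\ge0$ be an integer with $H_r-O_r\subseteq[-\Delta_r,\Delta_r]$.

Apply Lemma \ref{lem:translates} to all the $(Q_{r+1},\beta)$-coherent families of subsets of $H_r$, with $L$ sufficiently large in terms of $F$ and the choices made so far. Denote the resulting translations by $u_{r,1},\dots,u_{r,J}$. Call $\vec S=(S_1,\dots,S_J)$ \emph{eligible} if its entries lie in one such family. For every eligible $\vec S$ and all $o,o'\in O_r$, choose a set $D_r(\vec S,o,o')$ of $m_r$ integers of the form $d+o+o'-1$, with $d$ as in Lemma \ref{lem:translates}. There are at most $n_r$ of these sets. Since $L$ is large, the translates $u_{r,j}+H_r$ are disjoint, and we can choose the new sets greedily to be disjoint from these translates and from each other.

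Let $\cD_{r+1}$ consist of the new sets and of the translates $u_{r,j}+D$ with $j\in[J]$ and $D\in\cD_r$. Let $O_{r+1}:=\bigcup_j(u_{r,j}+O_r)$. Each $u_{r,j}$ is divisible by $Q_{r+1}$, and each new element is congruent to some $\beta+o+o'-1$ modulo $Q_{r+1}$. Hence \eqref{eq:local} holds at stage $r+1$.

For $s\in D_r(\vec S,o,o')$ and $j\in[J]$, the integer $a:=s-u_{r,j}-o$ equals $(d-u_{r,j})+o'-1$. Therefore
\begin{equation}\label{eq:serve}
a>F(\Delta_r+1),\qquad a+(s'-o')+1\text{ is prime for all }s'\in S_j.
\end{equation}
Take $\cD:=\cD_R$ and $Q:=Q_R$, and choose $\beta_p$ for $p>z_R$ so that $\beta$ avoids $H=H_R$. By \eqref{eq:size}, the cost of $\cD$ is at most $\e$.

\medskip\noindent\emph{Step 2: two samples.} For $\bj=(j_0,\dots,j_{R-1})\in[J]^R$, put
\[
o_r(\bj):=\sum_{s<r}u_{s,j_s}\in O_r,\qquad v_r(\bj):=\sum_{s\ge r}u_{s,j_s}.
\]
The sets $v_r(\bj)+H_r$ increase with $r$, and $v_r(\bj)+D\in\cD$ for every $D\in\cD_r$. Let $\bS'$ be a copy of $\bS$, and let $\bj,\bj'$ be uniform on $[J]^R$, all four being independent. Define
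\[
A_r:=\big(\bS\cap(v_r(\bj)+H_r)\big)-o_R(\bj),
\]
and define $A_r'$ in the same way from $\bS'$ and $\bj'$. These sets increase with $r$, and lie in $H_r-O_r$. Let $\mathcal E_r$ be the event that some $a\in A_{r+1}$ satisfies
\[
a>F(\Delta_r+1),\qquad a+a'+1\text{ is prime for all }a'\in A_r'.
\]
Let $\mathcal E_r'$ be the same event with the two samples interchanged. We claim that
\begin{equation}\label{eq:mutual}
\PP(\mathcal E_r\cap\mathcal E_r')\ge c^2/8\qquad(0\le r<R).
\end{equation}

Condition on $\bj$ and $\bj'$. Let $\mu$ be the law of $\bS^*:=(\bS'-v_r(\bj'))\cap H_r$, and let $\cF$ be its support. As $Q_{r+1}$ divides both $Q$ and $v_r(\bj')$, the family $\cF$ is $(Q_{r+1},\beta)$-coherent by \eqref{eq:hered}. So every tuple in $\cF^J$ is eligible, and we may define
\[
\mathcal G:=\big\{\vec S\in\cF^J:\ \bS\text{ meets }v_{r+1}(\bj)+D_r(\vec S,o_r(\bj),o_r(\bj'))\big\}.
\]
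Let $\mathcal R$ be the event that $\mu^{\otimes J}(\mathcal G)\ge c/2$. The conditional expectation of $\mu^{\otimes J}(\mathcal G)$ is at least $c$, so $\mathcal R$ has conditional probability at least $c/2$. Define $\mathcal R'$ by interchanging the samples. Given $\bj$ and $\bj'$, the event $\mathcal R$ depends only on $\bS$, and $\mathcal R'$ only on $\bS'$. Hence
\begin{equation}\label{eq:rich}
\PP(\mathcal R\cap\mathcal R')\ge c^2/4.
\end{equation}

Let $\mathcal G_j\subseteq\cF$ be the projection of $\mathcal G$ to the $j$-th coordinate. On $\mathcal R$ we have
\[
\frac c2\le\prod_{j=1}^J\mu(\mathcal G_j)\le\exp\Bigg(-\sum_{j=1}^J\big(1-\mu(\mathcal G_j)\big)\Bigg).
\]
The set $\mathcal G$ depends neither on $j_r$ nor on $\bS'$. So we may condition on all the remaining variables and average over these two, to obtain
\[
\PP(\mathcal R\text{ holds and }\bS^*\notin\mathcal G_{j_r})\le\frac{\log(2/c)}J\le\frac{c^2}{16}.
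\]
If $\bS^*\in\mathcal G_{j_r}$, then there are $\vec S$ with $S_{j_r}=\bS^*$ and $s\in D_r(\vec S,o_r(\bj),o_r(\bj'))$ with $v_{r+1}(\bj)+s\in\bS$. Then $s-u_{r,j_r}-o_r(\bj)\in A_{r+1}$. Since $A_r'=\bS^*-o_r(\bj')$, the event $\mathcal E_r$ holds by \eqref{eq:serve}. Thus $\PP(\mathcal R\setminus\mathcal E_r)\le c^2/16$, and likewise $\PP(\mathcal R'\setminus\mathcal E_r')\le c^2/16$. Together with \eqref{eq:rich}, this proves \eqref{eq:mutual}.

\medskip\noindent\emph{Step 3: alternation.} By \eqref{eq:mutual}, with probability at least $c^2/16$ the event $\mathcal E_r\cap\mathcal E_r'$ holds for at least $c^2R/16\ge2k$ values of $r$. Let $r_1<\dots<r_{2k}$ be such values. Let $a_i$ be the element given by $\mathcal E_{r_{2i-1}}$, and let $b_i-1$ be the element given by $\mathcal E'_{r_{2i}}$. If $i\le j$ then $a_i\in A_{r_{2j}}$, and if $i>j$ then $b_j-1\in A'_{r_{2i-1}}$. In both cases $a_i+b_j$ is prime. Also $a_i\le\Delta_{r_{2i}}$ and, for $i<k$, $b_i\le\Delta_{r_{2i+1}}+1$, which gives \eqref{eq:growth}. Finally $o_R(\bj)+a_i\in\bS$ for each $i$, so $\bS$ is successful.
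\end{proof}

All the information that we need about the primes is contained in the next proposition. Part (A) alone is essentially in \cite[Section 3]{TZ}.

\begin{prop}\label{prop:sieve}
There is an absolute constant $0<c<1$ with the following property. Let $\cD$ be a block system of cost at most $1$ with union $H$, and let $\beta$ be a residue sequence avoiding $H$. Then there is a random subset $\bS$ of $H$ such that
\begin{enumerate}
\item[\textnormal{(A)}] $\PP(\bS\cap D\ne\varnothing)\ge c$ for every $D\in\cD$;
\item[\textnormal{(B)}] the support of $\bS$ is $(Q,\beta)$-coherent for every squarefree $Q$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:many} using Proposition \ref{prop:sieve}]
Let $\cD^{(m)},H^{(m)},\beta^{(m)},Q^{(m)}$ be given by Lemma \ref{lem:construction} with this $c$ and $\e=2^{-m}$. Choose integers $1=Z_0<Z_1<\cdots$ with $Z_m>Q^{(m)}+\sum_{l\le m}|H^{(l)}|$. We define a residue sequence $\gamma$ and translates $Y_m=y_m+H^{(m)}$ recursively.

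At step $m$, first choose $\gamma_p$ for $Z_{m-1}<p\le Z_m$ so that $p\nmid\gamma_p+h$ for all $h\in\bigcup_{l<m}Y_l$. Then choose $y_m$ with $\gamma_p+y_m\equiv\beta_p^{(m)}\pmod p$ for all $p\le Z_m$, so large that $Y_m$ lies in $[m,\infty)$ and is disjoint from the earlier sets. The sequence $\gamma$ then avoids every $Y_m$.

The translated systems with $m\le M$ together have cost at most $1$. Let $\bS_M$ be the random set given by Proposition \ref{prop:sieve} for their union and $\gamma$. It is prime-producing by (B) and Lemma \ref{lem:translates}. By (A), (B) and \eqref{eq:hered}, the set $(\bS_M-y_m)\cap H^{(m)}$ satisfies the hypotheses of Lemma \ref{lem:construction}. So we may take $c_1=c^2/16$.
\end{proof}

\section{Proof of Proposition \ref{prop:sieve}}
Fix $\cD$, $H$ and $\beta$, and put $K:=|H|$. Implied constants, and the constants denoted by $C$, may depend on these data unless they are called absolute. We take $N$ so large that $w$ exceeds the diameter of $H$.

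\subsection{Setup}
Put
\[
X:=WN,\qquad\cL:=\log X,\qquad V:=\frac{\varphi(W)}W\cL,
\]
and note that $W\le\cL$. Let $b_N\in(X,X+W]$ be congruent to $\beta$ modulo $W$. We write
\[
n=n(x):=Wx+b_N,\qquad\Pi(x):=\prod_{h\in H}(n+h),
\]
so that $\Pi(x)$ is coprime to $W$. For smooth compactly supported $\phi:[0,\infty)\to\mathbb R$, let $s(\phi)$ be the supremum of its support, and let
\[
\lambda_\phi(m):=\sum_{d\mid m}\mu(d)\phi\Big(\frac{\log d}{\cL}\Big).
\]
For a function $\Phi$ on $[0,\infty)^D$ and a set $U\subseteq D$, let $I_U(\Phi)$ be the squared $L^2$ norm of the function obtained by integrating $\Phi$ over the variables indexed by $U$.

\begin{lem}\label{lem:weights}
For each $D\in\cD$ there are finitely many smooth compactly supported functions $\phi_{i,h}$, $h\in D$, with $\sum_{h\in D}s(\phi_{i,h})\le1/(100\log|D|)$ for each $i$, such that $\Phi_D:=\sum_i\prod_{h\in D}(-\phi_{i,h}'(t_h))$ satisfies
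\[
I_\varnothing(\Phi_D)=1,\qquad I_{\{h\}}(\Phi_D)\gg|D|^{-1},\qquad I_{\{h,h'\}}(\Phi_D)\ll|D|^{-2}
\]
for distinct $h,h'\in D$. The implied constants are absolute.
\end{lem}

\begin{proof}
Let $m:=|D|$ and $g(t):=\one_{[0,\sqrt m]}(t)/(1+t\log m)$. Then $\int g\asymp1$, $\gamma:=\int g^2\asymp1/\log m$ and $\int tg^2\ll1/\log m$. So the probability density $g^2/\gamma$ has mean at most an absolute constant $C_0$. Let $\Phi$ be the restriction of $\prod_hg(t_h)$ to the region $\sum_ht_h\le(2C_0+1)m$. Markov's inequality gives
\[
\tfrac12\gamma^m\le I_\varnothing(\Phi)\le\gamma^m,\qquad I_{\{h\}}(\Phi)\ge\tfrac12\Big(\int g\Big)^2\gamma^{m-1},\qquad I_{\{h,h'\}}(\Phi)\le\Big(\int g\Big)^4\gamma^{m-2}.
\]
Dilate the support by the factor $\sigma:=1/(200(2C_0+1)m\log m)$. This multiplies $I_U/I_\varnothing$ by $\sigma^{|U|}$, which gives the required ratios, and places the support in $\sum_ht_h\le1/(200\log m)$.

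The $I_U$ are continuous in $L^2$ on functions supported in a fixed bounded set. So we may replace $\Phi$ by a finite sum of products $\prod_hf_{i,h}(t_h)$ of smooth functions, each product supported in a very small cube meeting this region. Normalise, and put $\phi_{i,h}(t):=\int_t^\infty f_{i,h}$.
\end{proof}

Our sieve weight is
\begin{equation}\label{eq:nu}
\nu(x):=\one_{[N]}(x)\,V^K\prod_{D\in\cD}\Bigg(\sum_i\prod_{h\in D}\lambda_{\phi_{i,h}}(n+h)\Bigg)^2.
\end{equation}
Since $\nu\ll\cL^K\prod_h\tau(n+h)^2$, standard bounds for the divisor function give
\begin{equation}\label{eq:crude}
\nu\le N^{o(1)},\qquad\frac1N\sum_x\nu(x)^2\ll\cL^{O(1)}.
\end{equation}

\subsection{Fourier Estimates}
Besides the Bombieri--Vinogradov theorem, we use two known estimates. The first \cite[Lemma 2.2]{Vau} states that if $(a,q)=1$, $|\alpha-a/q|\le q^{-2}$ and $1\le Z\le N$, then
\begin{equation}\label{eq:vino}
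\sum_{\ell\le Z}\min\Big\{\frac N\ell,\frac1{\|\ell\alpha\|}\Big\}\ll\Big(\frac Nq+Z+q\Big)\log(2Zq).
\end{equation}
The second is a special case of a theorem of Shao and Ter\"av\"ainen \cite[Corollary 1.9]{ST}. For every $A\ge2$ there is $C_A$ such that, if $P$ is the product of the primes up to $(\log y)^{C_A}$, then
\begin{equation}\label{eq:ST}
\sum_{d\le y^{1/5}}\max_{(b,d)=1}\sup_\alpha\Bigg|\sum_{\substack{m\le y\\m\equiv b\ (d)}}\Big(\Lambda(m)-\frac{dP}{\varphi(dP)}\one_{(m,P)=1}\Big)e(\alpha m)\Bigg|\ll_A\frac y{(\log y)^A}.
\end{equation}

\begin{lem}\label{lem:fourier}
Let $H'\subseteq H$, and let $\phi_h,\psi_h$ $(h\in H')$ be fixed smooth functions with $\sum_h(s(\phi_h)+s(\psi_h))\le1/10$. Let $\Theta(x)$ be either $1$ \textnormal{(Case I)}, or $\frac{\varphi(W)}W\Lambda(n+h_0)$ with $h_0\in H\setminus H'$ \textnormal{(Case II)}. Put
\[
G(x):=\one_{[N]}(x)\,\Theta(x)\,V^{|H'|}\prod_{h\in H'}\lambda_{\phi_h}(n+h)\lambda_{\psi_h}(n+h).
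\]
There are functions $G_q$ on $\Z$, vanishing unless $q$ is squarefree and coprime to $W$, such that $G_1$ is constant,
\begin{equation}\label{eq:Gq}
G_1=\prod_{h\in H'}\int_0^\infty\phi_h'\psi_h'+o(1),\qquad|G_q(x)|\ll\prod_{p\mid q}C\Big(\one_{p\mid\Pi(x)}+\frac1p\Big),
\end{equation}
and, for any fixed $A_0$ and all $1\le Y\le\cL^{A_0}$,
\begin{equation}\label{eq:approx}
\Bigg\|G-\one_{[N]}\sum_{q\le Y}G_q\Bigg\|_u\ll Y^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
Expanding the divisor sums gives, for $x\in[N]$,
\[
G(x)=\Theta(x)\sum_{\bd}c_{\bd}\one_{x\equiv x_{\bd}\ (\ell)}.
\]
Here $\bd=(d_h,d_h')_{h\in H'}$ ranges over tuples for which the $[d_h,d_h']$ are squarefree, pairwise coprime and coprime to $W$, and $\ell=\prod_h[d_h,d_h']\le X^{1/10}$. We have $c_{\bd}\ll\cL^K$, and each $\ell$ arises from at most $\tau(\ell)^{O(1)}$ tuples. In Case II, each progression places $n+h_0$ in a reduced class modulo $W\ell$. We remove the multiplicities by the Cauchy--Schwarz inequality, in the form
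\begin{equation}\label{eq:CS}
\sum_{\ell\le X}\tau(\ell)^{O(1)}\e_\ell\ll\cL^{O(1)}\Bigg(\sum_{\ell\le X}\e_\ell\Bigg)^{1/2}\qquad\text{when }0\le\e_\ell\ll\cL^{O(1)}/\ell.
\end{equation}
Let $A$ be large in terms of $A_0$ and $K$. The exponents $O(1)$ below do not depend on $A$. By Dirichlet's theorem, write $\alpha=a/q+\eta$ with $(a,q)=1$, $q\le N/\cL^A$ and $|\eta|\le\cL^A/(qN)$.

\medskip\noindent\emph{Minor arcs.} Suppose that $q>\cL^A$. We claim that
\begin{equation}\label{eq:minor}
\widehat G(\alpha)\ll\cL^{O(1)-A/2}.
\end{equation}
In Case I the sum over each progression is $O(\min\{N/\ell,\|\ell\alpha\|^{-1}\})$, so \eqref{eq:minor} follows from \eqref{eq:vino} and \eqref{eq:CS}.

In Case II the sum over each progression is, up to a bounded factor, a difference of two sums of $\Lambda(m)e(\alpha m/W)$ over $m\le y$ in a reduced class modulo $W\ell$. The two values $y\asymp X$ do not depend on $\bd$. By \eqref{eq:ST} and \eqref{eq:CS}, we may replace $\Lambda(m)$ by $\one_{(m,P)=1}$ times a factor $O(\cL)$ depending on $\ell$. With $t:=\lfloor\cL^{1/2}\rfloor$, the Bonferroni inequalities give
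\[
\one_{(m,P)=1}=\sum_{\substack{\ell'\mid(m,P)\\\omega(\ell')<t}}\mu(\ell')+O\Bigg(\sum_{\substack{\ell'\mid(m,P)\\\omega(\ell')=t}}1\Bigg).
\]
All these $\ell'$ are $X^{o(1)}$ and coprime to $W\ell$. The error term contributes
\[
\ll\frac N\ell\cdot\frac1{t!}\Bigg(\sum_{p\mid P}\frac1p\Bigg)^t\ll\frac N\ell e^{-t}
\]
to each sum, which is negligible. Each $\ell'$ in the main term contributes $O(\min\{N/(\ell\ell'),\|\ell\ell'\alpha\|^{-1}\})$. Grouping terms by the product $\ell\ell'\le X^{1/5}$, we obtain \eqref{eq:minor} as in Case I.

\medskip\noindent\emph{Major arcs.} Suppose that $q\le\cL^A$. Put $\theta_p(x):=\frac p{p-1}\one_{p\nmid n+h_0}$ if we are in Case II and $p>w$, and put $\theta_p:=1$ otherwise. Split each progression into classes modulo $q\ell$ and remove $e(\eta x)$ by partial summation. Counting trivially in Case I, and using the Bombieri--Vinogradov theorem with \eqref{eq:CS} in Case II, we get
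\begin{equation}\label{eq:major}
\widehat G(\alpha)=\mathfrak S(a/q)\,\widehat{\one_{[N]}}(\eta)+O(\cL^{-A}),
\end{equation}
where, for any $q$, we define
\[
\mathfrak S(a/q):=\sum_{\bd}c_{\bd}\ \E_{x\bmod q\ell}\ \one_{x\equiv x_{\bd}\ (\ell)}\,e(ax/q)\prod_{p\mid q\ell}\theta_p(x).
\]

We evaluate this as in \cite[Lemma 4.1]{Pol}. By Fourier inversion, $\phi_h(t)=\int\widetilde\phi_h(\xi)e^{-(1+i\xi)t}\,d\xi$ for $t\ge0$, with $\widetilde\phi_h$ rapidly decreasing, and similarly for $\psi_h$. Put $s_h:=(1+i\xi_h)/\cL$, $s_h':=(1+i\xi_h')/\cL$, and
\[
\Psi_p(x):=\theta_p(x)\prod_{h\in H'}\big(1-z_{h,p}\one_{p\mid n+h}\big),\qquad z_{h,p}:=p^{-s_h}+p^{-s_h'}-p^{-s_h-s_h'}.
\]
This function has period $p$; let $E_p$ be its mean. Write $d\Xi:=\prod_h\widetilde\phi_h(\xi_h)\widetilde\psi_h(\xi_h')\,d\xi_h\,d\xi_h'$. The sum over $\bd$ factors as an absolutely convergent Euler product, giving
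\begin{equation}\label{eq:euler}
\mathfrak S(a/q)=V^{|H'|}\int\Bigg(\E_{x\bmod q}\,e(ax/q)\prod_{p\mid q}\Psi_p(x)\Bigg)\prod_{p\nmid q}E_p\,d\Xi.
\end{equation}
For $p\le w$ we have $\Psi_p=1$. For $p>w$ we have $E_p=1-\sum_hz_{h,p}/p^*$, where $p^*=p$ in Case I and $p^*=p-1$ in Case II. Hence $|E_p|\ge1/2$, $\prod_pE_p\ll\cL^{O(1)}$, and
\[
E_p=\big(1+O(p^{-2})\big)\prod_{h\in H'}\frac{(1-p^{-1-s_h})(1-p^{-1-s_h'})}{1-p^{-1-s_h-s_h'}}\qquad(p>w).
\]
If $\Re s>0$ and $|s|\ll\cL^{-1/2}$, then the pole of $\zeta$ gives $\prod_{p>w}(1-p^{-1-s})=(1+o(1))sW/\varphi(W)$. So when all $|\xi_h|,|\xi_h'|\le\cL^{1/2}$,
\[
V^{|H'|}\prod_pE_p=(1+o(1))\prod_{h\in H'}\frac{(1+i\xi_h)(1+i\xi_h')}{2+i\xi_h+i\xi_h'}.
\]
The remaining range is negligible by rapid decay. It follows that
\begin{equation}\label{eq:abs}
V^{|H'|}\int\Big|\prod_pE_p\Big|\,|d\Xi|\ll1.
\end{equation}
Writing $(2+i\xi+i\xi')^{-1}=\int_0^\infty e^{-(2+i\xi+i\xi')t}\,dt$, it also follows that $\mathfrak S(0)=\prod_h\int_0^\infty\phi_h'\psi_h'+o(1)$.

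Now define $G_q(x):=\sum_a\mathfrak S(a/q)e(-ax/q)$, summed over the reduced classes $a$ modulo $q$. By \eqref{eq:euler}, this vanishes unless $q$ is squarefree and coprime to $W$, in which case
\[
G_q(x)=V^{|H'|}\int\prod_{p\mid q}(\Psi_p(x)-E_p)\prod_{p\nmid q}E_p\,d\Xi.
\]
As $\Psi_p(x)-E_p\ll\one_{p\mid\Pi(x)}+1/p$, we deduce \eqref{eq:Gq} from \eqref{eq:abs}. Averaging \eqref{eq:Gq} over $x$ gives $\mathfrak S(a/q)\ll\prod_{p\mid q}(C/p)\le q^{-1/2}$, since every prime involved exceeds $w$.

Finally, consider any $\alpha$. If $q'\le Y$ and $a'/q'\not\equiv a/q\pmod1$, then $\|\alpha-a'/q'\|\ge1/(2qq')\ge\cL^A/(2NY)$. So the transform of $\one_{[N]}\sum_{q'\le Y}G_{q'}$ at $\alpha$ is
\[
\one_{q\le Y}\,\mathfrak S(a/q)\,\widehat{\one_{[N]}}(\eta)+O(Y^3\cL^{-A}).
\]
Comparing with \eqref{eq:minor} and \eqref{eq:major} proves \eqref{eq:approx}.
\end{proof}

For a constant $\sigma$, write $f\approx\sigma$ to mean that $\|f-\sigma\one_{[N]}\|_u=o(1)$.

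\begin{lem}\label{lem:moments}
We have $\nu\approx1$, and $\nu\one_{n+h\text{ prime}}\approx I_{\{h\}}(\Phi_D)$ for $h\in D\in\cD$. For distinct $h,h'\in D$ there is a function $\nu_{h,h'}\ge\nu\one_{n+h,\,n+h'\text{ prime}}$ with $\nu_{h,h'}\approx C_1I_{\{h,h'\}}(\Phi_D)$, where $C_1$ is absolute.
\end{lem}

\begin{proof}
Taking $Y=w$ in Lemma \ref{lem:fourier} gives $G\approx\prod_h\int\phi_h'\psi_h'$. Since the cost is at most $1$, Case I applies to each term in the expansion of \eqref{eq:nu}. Hence $\nu\approx\prod_DI_\varnothing(\Phi_D)=1$.

If $n+h$ is prime, then $\lambda_{\phi_{i,h}}(n+h)=\phi_{i,h}(0)$. Make this substitution in \eqref{eq:nu}, and replace one factor $V$ by $\frac{\varphi(W)}W\Lambda(n+h)$. By Case II, the resulting function is $\approx I_{\{h\}}(\Phi_D)$. It equals $(1+o(1))\nu$ when $n+h$ is prime, and higher prime powers contribute $O(N^{-1/2+o(1)})$ to its mean. This proves the second assertion.

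For the third, fix a smooth $\chi$ with $\chi(0)=1$ and $s(\chi)\le1/100$. Define $\nu_{h,h'}$ by replacing $\phi_{i,h}$ and $\phi_{i,h'}$ in \eqref{eq:nu} by $\phi_{i,h}(0)\chi$ and $\phi_{i,h'}(0)\chi$. It is nonnegative, and equals $\nu$ when $n+h$ and $n+h'$ are prime. Case I gives the assertion with $C_1=(\int\chi'^2)^2$.
\end{proof}

\subsection{Correlations and Large Values}
Condition (iii) of Definition \ref{def:coherent} will come from the next two lemmas.

\begin{lem}\label{lem:corr}
We have $\cM_t(\nu)=O_t(1)$ for every $t\in\N$.
\end{lem}

\begin{proof}
The function $\rho_\nu$ is even and supported on $[-N,N]$, and $m=0$ contributes $o(1)$ by \eqref{eq:crude}. Let $1\le m\le N$. By positivity we may drop the cutoff $\one_{[N]}(x+m)$ from $\rho_\nu(m)$. Now expand as in Case I of Lemma \ref{lem:fourier}, with $q=1$ and with the $2K$ shifts $H\cup(H+Wm)$. The moduli are at most $X^{1/25}$. So, up to $o(1)$, we obtain a bounded number of integrals
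\[
V^{2K}\int\prod_{p>w}E_p(m)\,d\Xi,
\]
where $E_p(m)$ is the mean of $\prod_h(1-z_{h,p}\one_{p\mid n+h})$, the product being over these $2K$ shifts.

Put $\Delta(m):=\prod_{h,h'\in H}(Wm+h-h')\ne0$. If $p\nmid\Delta(m)$, then the shifts are distinct modulo $p$, and $E_p(m)=1-\sum_hz_{h,p}/p$. Otherwise both sides of this equation are $1+O(1/p)$. The bound \eqref{eq:abs} involves the shifts only through their number, and so it gives
\[
\rho_\nu(m)\ll\prod_{p\mid\Delta(m),\ p>w}\Big(1+\frac Cp\Big).
\]
For any fixed $C'$ and $g\in H-H$, we have
\[
\frac1N\sum_{m\le N}\ \prod_{p\mid Wm+g,\ p>w}\Big(1+\frac{C'}p\Big)\le\sum_{d\le2X}\frac{C'^{\,\omega(d)}}d\Big(\frac1d+\frac1N\Big)\ll1.
\]
The lemma follows by H\"older's inequality.
\end{proof}

\begin{lem}\label{lem:large}
Let $0\le f\le\nu$ and $\cL^{-1}\le\e\le1$. The set where $|\widehat f|\ge\e$ is covered by $O(\e^{-3})$ arcs of radius $1/N$, and
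\[
N\int_{|\widehat f|<\e}|\widehat f|^4\ll\e.
\]
\end{lem}

\begin{proof}
By \eqref{eq:crude} and Parseval's identity, there is a constant $A_1\ge1$ such that the set where $|\widehat f|<\cL^{-A_1}$ contributes $O(\cL^{-1})$. By dyadic decomposition, it suffices to prove the following. If $\cL^{-A_1}\le\delta\le1$, and $\Gamma$ is a $1/N$-separated set on which $|\widehat f|\ge\delta$, then $|\Gamma|\ll\delta^{-3}$.

Choose unimodular $c_\gamma$ with $c_\gamma\widehat f(\gamma)=|\widehat f(\gamma)|$, and put $U(x):=\sum_{\gamma\in\Gamma}c_\gamma e(\gamma x)$. Write $\E$ for the average over $x\in[N]$. Then $\delta|\Gamma|\le\E\,\nu|U|$, and hence $\delta^2|\Gamma|^2\ll\E\,\nu|U|^2$.

Let $\nu^\sharp$ be the sum of the approximations \eqref{eq:approx} to the terms of $\nu$, with $Y=C\delta^{-4}$. Replacing $\nu$ by $\nu^\sharp$ changes $\E\,\nu|U|^2$ by $O(Y^{-1/2}|\Gamma|^2)$, which can be absorbed if $C$ is large. Since $Y^4\le N$, expanding the fourth power and using \eqref{eq:Gq} gives
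\[
\E|\nu^\sharp|^4\ll\prod_{w<p\le Y}\E_{x\bmod p}\Big(1+C\one_{p\mid\Pi(x)}+\frac Cp\Big)^4\ll(\log2Y)^{O(1)}.
\]
The large sieve gives $\E|U|^2\ll|\Gamma|$. As $|U|\le|\Gamma|$, we get $\E|U|^{8/3}\ll|\Gamma|^{5/3}$. H\"older's inequality now yields
\[
\delta^2|\Gamma|^2\ll(\log(2/\delta))^{O(1)}|\Gamma|^{5/4},
\]
and so $|\Gamma|\ll\delta^{-3}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sieve}(A) and (B)}
For $S\subseteq H$, let $f_S$ be the restriction of $\nu$ to those $x$ for which $\{h\in H:n+h\text{ is prime}\}=S$. Thus $\sum_Sf_S=\nu$, and condition (i) of Definition \ref{def:coherent} holds by \eqref{eq:crude}.

Let $\cL^{-1}\le\e\le1/10$. By Lemma \ref{lem:large}, there is a set $\Gamma$ of $O(\e^{-3})$ frequencies such that every $\alpha$ with $\max_S|\widehat{f_S}(\alpha)|\ge\e$ lies within $1/N$ of $\Gamma$. Put
\[
\mathcal B:=\{y\in\Z:|y|\le\e N,\ \|\gamma y\|\le\e\text{ for all }\gamma\in\Gamma\}.
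\]
The pigeonhole principle gives $|\mathcal B|\gg_\e N$. Let $\kappa$ be the law of the sum of two independent uniform elements of $\mathcal B$. The function $\check\kappa(\alpha):=\sum_y\kappa(y)e(\alpha y)$ takes values in $[0,1]$ and has integral $1/|\mathcal B|$. Hence, for any finitely supported $f$,
\begin{equation}\label{eq:smooth}
\sup_y|(f*\kappa)(y)|\le\frac N{|\mathcal B|}\|f\|_u\ll_\e\|f\|_u.
\end{equation}
Put $g_S:=f_S*\kappa$. We have $1-\check\kappa\ll\e$ within $1/N$ of $\Gamma$, so Lemmas \ref{lem:corr} and \ref{lem:large} give
\[
\cM_2(f_S-g_S)=N\int_0^1|\widehat{f_S}|^4(1-\check\kappa)^4\ll\e.
\]
Now let $\e=\e(N)$ tend to zero sufficiently slowly. Since $\cM_t(f_S)\le\cM_t(\nu)$, condition (iii) holds for every $S$.

By \eqref{eq:smooth} and Lemma \ref{lem:moments}, we have $\sum_Sg_S\le2\cdot\one_{[-N,2N]}$ for large $N$. If $N/4\le y\le3N/4$, then $(\one_{[N]}*\kappa)(y)=1$. For such $y$ and every $D\in\cD$, the same estimates and Lemma \ref{lem:weights} give
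\[
\sum_Sg_S(y)|S\cap D|\gg1,\qquad\sum_Sg_S(y)|S\cap D|\big(|S\cap D|-1\big)\ll1,
\]
with absolute implied constants once $N$ is large. By the Cauchy--Schwarz inequality, there is an absolute $0<c<1$ with
\begin{equation}\label{eq:hit}
\sum_{S:\,S\cap D\ne\varnothing}g_S(y)\ge3c.
\end{equation}

For each such $y$, put $\cF(y):=\{S\subseteq H:g_S(y)\ge c2^{-K}\}$. There are at most $2^{2^K}$ possible families. So $\cF(y)$ takes a constant value $\cF_N$ on a set $E\subseteq[N/4,3N/4]$ with $|E|\gg N$. Moreover, $\cF_N$ takes a constant value $\cF$ on a set of large $N$ belonging to $\mathcal U$. This family satisfies (ii). Any fixed squarefree $Q$ divides $W$ for large $N$, and then $b_N\equiv\beta\pmod Q$. Thus $\cF$ is $(Q,\beta)$-coherent for every squarefree $Q$.

Finally, fix one such $N$ and one $y\in E$. Let $\bS$ take each value $S\in\cF$ with probability proportional to $g_S(y)$. Its support is $\cF$, which proves (B). The sets outside $\cF$ have total weight at most $c$, and all the weights sum to at most $2$. So \eqref{eq:hit} gives $\PP(\bS\cap D\ne\varnothing)\ge c$, which is (A). This completes the proof of Proposition \ref{prop:sieve}, and hence of Theorem \ref{thm:main}. \qed

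\section{The Remaining Obstacle to Conjecture \ref{conj:main}}\label{sec:limit}
In Lemma \ref{lem:construction}, neither the number $J$ of copies per stage nor the probability bound \eqref{eq:mutual} depends on the number $R$ of stages. The dependence on $R$ enters through \eqref{eq:size}. A block created at the first stage appears $J^{R-1}$ times in the final system, and each copy needs its own share of the sieve level. The first blocks must therefore grow with $R$. Consequently the initial terms of our sequences depend on $k$, and we cannot let $k\to\infty$ by compactness. To reach Conjecture \ref{conj:main} along these lines, one would need a version of Proposition \ref{prop:sieve} for arbitrarily many blocks of one fixed size, and we do not know how to prove this.

\end{document}
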